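\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\newcommand{\bbE}{\mathbb{E}}
\newcommand{\Real}{\mathop{\rm Re}}
\newcommand{\Image}{\mathop{\rm Im}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\trho}{\tilde\rho}

\begin{document}

\begin{center}
{\bf\large A uniform version of Selberg's theorem\\
for the $L$-functions of arbitrary cusp forms}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\bf \S 1. Introduction. Statement of the main result}
\end{center}

Selberg's theorem \cite{S1} says that the critical line carries a positive proportion of the zeros of the Riemann zeta-function. The proportion is now known to exceed $2/3$ \cite{AF}. Hafner \cite{Ha} transferred the theorem to Hecke eigenforms of level one, and Rezvyakova \cite{R1} to eigenforms of any level, character and integral weight. Numerical proportions for a fixed newform were found by Bernard \cite{Be} and by Andersen and Thorner \cite{AT}, who reached $6.96\%$.

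The $L$-function of a cusp form which is not an eigenform has in general no Euler product. Linear combinations of Euler products were treated conditionally by Bombieri and Hejhal \cite{BH} and unconditionally by Selberg \cite{S2}. The proportions obtained by Selberg's argument decay with the number $m$ of terms: it gives the order $1/(m\ln m)$ for Dirichlet $L$-functions in \cite{Do}, and $1/m$ for functions of degree two in \cite{R2}. (For two Dirichlet $L$-functions, Lamzouri \cite{La} obtains $31\%$.) In these works the combination is fixed and the height tends to infinity. They use the fact that one term then dominates all the others at most points, and the error in this statement is only a negative power of $\ln\ln T$.

Here we remove the eigenform hypothesis from the theorem of \cite{R1} and make its constant absolute. On the span of the newforms our bound holds as soon as the height exceeds a fixed power of the weight and the level. The number of terms may then be as large as a power of the height, and no term need dominate.

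Let $k\ge1$ and $D\ge1$ be integers, and let
$$
f(z)=\sum_{n\ge1}r(n)n^{\frac{k-1}2}e^{2\pi inz}
$$
belong to the space $S_k(\Gamma_1(D))=\bigoplus_\chi S_k(\Gamma_0(D),\chi)$. Put
$$
L(s)=\sum_{n\ge1}\frac{r(n)}{n^s},\qquad
\Lambda(s)=\Bigl(\frac{2\pi}{\sqrt D}\Bigr)^{-s-\frac{k-1}2}\Gamma\Bigl(s+\frac{k-1}2\Bigr)L(s).
$$
Our only assumption is the functional equation
\begin{equation}\label{fe}
\Lambda(s)=\theta\,\overline{\Lambda(1-\bar s)},\qquad |\theta|=1 .
\end{equation}
The \emph{new subspace} is the linear span of the newforms of weight $k$ and level $D$, with all characters. Let $N_0(T)$ count the zeros $\frac12+it$ of $L(s)$ which have odd order and $0<t\le T$.

\begin{theorem}\label{th1}
There are absolute constants $c>0$ and $A>0$ with the following property. Let $f\in S_k(\Gamma_1(D))$ be non-zero and satisfy \eqref{fe}. Then
$$
N_0(T)\ge c\,T\ln T
$$
in each of the following cases:

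{\rm I)} $f$ lies in the new subspace and $T\ge(2kD)^A$;

{\rm II)} $f$ is arbitrary and $T\ge C(D)k^A$, where $C(D)$ depends only on $D$.
\end{theorem}

For fixed $f$, the number $N(T)$ of all zeros with $0<\Image s\le T$ is asymptotic to $\pi^{-1}T\ln T$. This gives

\begin{corollary}
For every $f$ as in theorem \ref{th1}, $\liminf_{T\to\infty}N_0(T)/N(T)\ge\pi c$.
\end{corollary}

Case I contains every form of level one with real coefficients. It also contains every non-zero real linear combination of the Hecke $L$-functions of non-real class group characters of the field of discriminant $-D$. The range in case I is best possible apart from the value of $A$:

\begin{proposition}\label{pr}
Let $D=1$ and $12\mid k$, or let $k=2$ and let $D\equiv11\pmod{12}$ be prime. Then $f(z)=(\eta(z)\eta(Dz))^k$ lies in the new subspace, satisfies \eqref{fe}, and has $N_0(T)=0$ for $T\le k^{1/2}D^{1/4}$.
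\end{proposition}

We do not compute $c$ or $A$, and for a fixed newform we claim no gain over the numerical value in \cite{AT}. One would expect $C(D)$ in case II to be a power of $D$. We have not been able to prove this.

\begin{center}
{\bf \S 2. Main and auxiliary statements}
\end{center}

The letter $C$ denotes absolute constants, not always the same. Implied constants are absolute unless a dependence is shown. Put
$$
Q=2kD,\qquad X=T^{1/A_0},\qquad H=T/\sqrt k,\qquad J=[T,T+H],
$$
where $A_0$ is a large absolute constant. We assume that $X\ge\max(Q,X_0)$. The large number $X_0$ is chosen last. It is absolute in case I and depends only on $D$ in case II. After multiplying $f$ by a constant we may assume that $\theta=1$.

As in \cite{Ha} and \cite{R1}, we restrict $f$ to a ray. Let $\delta=k/(2T)$, $\gamma=\pi/2-\delta$, and
$$
g(v)=\Gamma(k)^{-1/2}(2ue^{i\gamma}\sin\delta)^{k/2}\exp(-ue^{i\gamma}),\qquad u=2\pi e^v/\sqrt D .
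$$
Then $\int|g|^2=1$, $|g(v)|^2\ll ke^v/T$, and
$$
\hat g(t)=\int g(v)e^{itv}dv=\Gamma(k)^{-1/2}(2\sin\delta)^{k/2}\Bigl(\frac{2\pi}{\sqrt D}\Bigr)^{-it}\Gamma\Bigl(\frac k2+it\Bigr)e^{\gamma t}.
$$
Write $\ell(t)=\ln(t\sqrt D/2\pi)$. For $t\in J$ and $|u|\le T^{1/10}$, Stirling's formula gives
\begin{equation}\label{st}
|\hat g(t)|^2\asymp H^{-1},\qquad
\hat g(t+u)=\hat g(t)e^{iu\ell(t)}\bigl(1+O(k(1+u^2)/T)\bigr).
\end{equation}
With $z=x+iy=e^v(-\cos\delta+i\sin\delta)/\sqrt D$, put
\begin{equation}\label{ray}
\varphi(v)=\sum_n\frac{r(n)}{\sqrt n}\,g(v+\ln n)=e^{ik\gamma/2}\,\Gamma(k)^{-1/2}(4\pi y)^{k/2}f(z).
\end{equation}
The Fourier transform of $\varphi$ is $\fF(t)=\hat g(t)L(\frac12+it)$. This is a positive multiple of $\Lambda(\frac12+it)$, so it is real.

\begin{theorem}\label{th2}
There are absolute constants $A_0$, $V$ and $c_1>0$ such that, with $h=V/\ln X$, the set of $t\in J$ for which $\fF$ changes sign in $[t-h,t+h]$ has measure at least $c_1H$.
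\end{theorem}

A single sign change accounts for a set of measure at most $2h$. So $[T-1,T+H+1]$ contains $\gg H\ln T$ sign changes. The interval $(0,T]$ contains $\gg\sqrt k$ disjoint intervals of this form at heights $\asymp T$, and theorem \ref{th1} follows.

We now describe the mollifier. By the theory of newforms,
$$
L(s)=\sum_jP_j(s)L_j(s),\qquad L_j(s)=\sum_n\frac{r_j(n)}{n^s},\qquad P_j(s)=\sum_{d\mid D}b_{j,d}\,d^{1/2-s},
$$
where the $L_j$ belong to distinct normalized newforms $f_j$ of weight $k$ and of levels dividing $D$. There are at most $Q^C$ of them. In case I each $P_j$ is constant. We scale $f$ so that $\sum|b_{j,d}|^2=1$. By \cite{De}, \cite{DS}, the two local parameters of $L_j$ at each prime have modulus at most~$1$.

Let $\omega$ be a completely multiplicative function on the positive rationals whose values $\omega(p)$ are independent and uniform on the unit circle. The symbols $\bbE$ and $\|\cdot\|_q$ refer to this probability measure, and $\partial_p$ is the derivative with respect to $\arg\omega(p)$. A \emph{polynomial of length at most $M$} is a linear combination $W(\omega)$ of the $\omega(a/b)$ with $a,b\le M$. We write $W(t)$ for its value at $\omega(n)=n^{-it}$. Put
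$$
P_j(\omega)=\sum_db_{j,d}\,\omega(d),\qquad
m_{j,p}=\sum_{e\ge0}\frac{|r_j(p^e)|^2}{p^e},\qquad
l_{j,p}(\omega)=\frac1{m_{j,p}}\Bigl|\sum_{e\ge0}\frac{r_j(p^e)\omega(p)^e}{p^{e/2}}\Bigr|^2 .
$$
Let $R_j$ be the residue of $\sum|r_j(n)|^2n^{-s}$ at $s=1$. It is standard that $Q^{-C}\le R_j\le Q^C$. For $Z\ge X$ define
$$
\rho_Z(\omega)=\sum_jR_j|P_j(\omega)|^2\prod_{p\le Z}l_{j,p}(\omega),\qquad
\omega_{Z,w}(n)=\omega(n)n^{w/\ln Z}.
$$
The function $\rho_Z$ plays the part of the variance of $L$ when the $\omega(p)$ with $p\le Z$ are given. Our mollifier approximates $\rho_X^{-1/2}$. This function is not a product over primes, so the usual truncation of an Euler product is not available. The following lemma replaces it.

\begin{lemma}\label{lap}
For every $\varepsilon>0$ there is $B(\varepsilon)$ with the following property. For any set of primes $p\le Z$ there is a linear operator $\cK$, taking real functions of these $\omega(p)$ to real polynomials in them of length at most $Z^{B(\varepsilon)}$, such that
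$$
\|(\cK u)/u-1\|_8\le\varepsilon
$$
for every smooth $u>0$ which satisfies $|\partial_p\ln u|\le100/\sqrt p$ for all these $p$.
\end{lemma}

Fix a smooth function $\alpha\ge0$, not identically zero, with support in $[0,1]$. The next two statements are the main lemmas.

\begin{lemma}\label{lmol}
There are absolute constants $B,B_2,C_1\ge1$ and $c_0>0$, and a polynomial $W=\sum w_\nu\omega(\nu)\ge0$ in the $\omega(p)$, $p\le X$, of length at most $X^B$ and with $\sum|w_\nu|\le X^C$, such that the following hold.

a) For real $\tau$ we have $\bbE\,\rho_X(\omega)W(\omega_{X,i\tau})^2\ll(1+|\tau|)^C$.

b) Let $K\ge2$, $Y=X^K$, $A_0\ge C_1K$, and
$$
S(t)=\sum_n\frac{r(n)}{n^{1/2+it}}\,\alpha\Bigl(\frac{\ln n-\ln(t/T)}{\ln Y}-B_2\Bigr).
$$
Then $|S(t)|W(t)\ge K^{-C_1}\sqrt{\ln X}$ on a subset of $J$ of measure at least $c_0H$.
\end{lemma}

The first coefficients of a general cusp form can be far larger than the later ones, so we separate them. Fix a smooth function $\vartheta_0$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For a constant $B_1$ put
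$$
\vartheta(n)=\vartheta_0\Bigl(\frac{\ln n}{\ln X}-B_1\Bigr),\qquad
E(t)=\sum_n\frac{r(n)\vartheta(n)}{n^{1/2+it}},\qquad
\fG=\fF-2\Real(\hat gE).
$$

\begin{lemma}\label{lmv}
Let $B_1$ and then $A_0$ be large enough absolute constants. For $0<h\le1$ and any Schwartz function $\kappa$,

a) $\displaystyle\int\fG(t)^2W(t)^2dt\ll\ln T$,

b) $\displaystyle\int\Bigl|\frac1{2h}\int_{-h}^h\fG(t+u)W(t+u)\,du\Bigr|^2dt\ll\frac1h$,

c) $\displaystyle\int\Bigl|\int\kappa(u)\fG(t+u)\,du\Bigr|^2W(t)^2dt\ll\int|\kappa(u)|^2(1+|u|\ln X)^Cdu$.
\end{lemma}

We have no useful mean value bound for $E$. What we use instead is that it varies slowly at most points.

\begin{lemma}\label{lexp}
Let $G(t)=\sum_{j\le n}a_je^{i\lambda_jt}$ be not identically zero, with real $\lambda_j$, $|\lambda_j|\le\Delta$ and $n\le\Delta H$. Let $\varepsilon>0$. For all $t\in J$ outside a set of measure $\varepsilon H$, and all complex $|u|\le H$,
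$$
\Bigl|\frac{G(t+u)}{G(t)}-1\Bigr|\le\exp\bigl(C(\varepsilon)(\Delta|u|+\Delta^2|u|^2)\bigr)-1 .
$$
\end{lemma}

The last lemma of this section evaluates diagonal terms. Let $\Omega$ be smooth on $(0,\infty)$, and suppose that every $(\xi\partial_\xi)^i\Omega$ is $O(\xi)$ at $0$ and decays rapidly at $\infty$. Put
$$
[\Omega]=\sum_{i\le C}\int_0^\infty|(\xi\partial_\xi)^i\Omega(\xi)|\,\xi^{-1/4}\frac{d\xi}\xi .
$$

\begin{lemma}\label{lrs}
a) Let $\nu,\nu'$ be positive rationals composed of primes $p\le Z$, with numerators and denominators at most $M$. Then
$$
\sum_{\nu m=\nu'n}\frac{r(m)\overline{r(n)}}{\sqrt{mn}}\,\Omega(\nu m)
=\bbE\bigl(\rho_Z(\omega)\,\omega(\nu/\nu')\bigr)\int_0^\infty\Omega(\xi)\frac{d\xi}\xi+O\bigl((QM)^C[\Omega]\bigr).
$$

b) Let $d$ be square-free and $g_j(d)=\prod_{p\mid d}(1-m_{j,p}^{-1})$. Then
$$
\sum_{d\mid m}\frac{r_j(m)\overline{r_{j'}(m)}}m\,\Omega(m)
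=1_{j=j'}R_jg_j(d)\int_0^\infty\Omega(\xi)\frac{d\xi}\xi+O\bigl((Qd)^C[\Omega]\bigr).
$$
\end{lemma}

\begin{proof}
Express $r$ through the $r_j$ and apply Mellin inversion. Each resulting Dirichlet series is the product of
$$
L(1+s,f_j\times\overline{f_{j'}})/L(2+2s,\chi_j\overline{\chi_{j'}})
$$
and of factors at the primes occurring in $D,\nu,\nu',d$. Here $\chi_j$ is the character of $f_j$. By the bound for the local parameters, the product of the extra factors is holomorphic for $\Real s\ge-1/4$. It is $O((QM)^C)$, respectively $O((Qd)^C)$, when $-1/4\le\Real s\le1$.

Move the contour to $\Real s=-1/4$, where the Rankin--Selberg function is $O((Q(1+|s|))^C)$ by convexity \cite[Ch.~5]{IK}. There is a pole only if $j=j'$, and it is at $s=0$. The residue is obtained from $R_j$ by replacing $m_{j,p}$ with the corresponding local sum at each of the primes above. In b) this gives $R_jg_j(d)$. In a) the local sums divided by $m_{j,p}$ are Fourier coefficients of $l_{j,p}$, and summing them against $b_{j,d}\overline{b_{j,d'}}$ gives the stated mean value.
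\end{proof}

\begin{center}
{\bf \S 3. Proof of theorem \ref{th2}}
\end{center}

We shall choose the large constants $K$, $V$, $A_0$, $X_0$ in this order. Implied constants do not depend on them unless this is shown. Write
$$
F=\sqrt{H/\ln X}\;\fF W=F_1+F_2,\qquad F_2=\sqrt{H/\ln X}\;\fG W,\qquad
e(t)=\frac{|E(t)|W(t)}{\sqrt{\ln X}} .
$$
Let $M_t$ denote the average over $[t-h,t+h]$, and put
$$
\langle\kappa,\Psi\rangle=\sqrt{H/\ln X}\;W(t)\int\kappa(u)\Psi(t+u)\,du .
$$
We shall discard seven subsets of $J$, each of measure at most $c_0H/20$.

Apply lemma \ref{lexp} to $E$ and to $W$ with $\Delta=C\ln X$. (If $E$ vanishes identically, all terms containing it are absent.) We obtain $r_0\asymp1/\ln X$ such that, outside two discarded sets, both $G=E$ and $G=W$ satisfy, for complex $u$,
\begin{equation}\label{slow}
\Bigl|\frac{G(t+u)}{G(t)}-1\Bigr|\le\frac1{100}\quad(|u|\le2r_0),\qquad
\frac{G(t+u)}{G(t)}\ll_V1\quad(|u|\le2h).
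\end{equation}

Let $\beta$ be smooth, $0\le\beta\le1$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. Define
$$
k_0(u)=\frac1{2\pi}\int\alpha\Bigl(\frac x{\ln Y}-B_2\Bigr)e^{iux}dx,\qquad \kappa_0(u)=k_0(u)e^{-iu\ell(T)},
$$
$$
\kappa_1(u)=\kappa_0(u)\beta(u/r_0),\qquad \kappa_2=\kappa_0-\kappa_1,\qquad
\kappa_3(u)=r_0^{-1}\beta(u/r_0)e^{-iu\ell(T)} .
$$
For every $n$ we have $k_0(u)\ll_n(1+|u|\ln Y)^{-n}\ln Y$. Also $|u|\ln Y\gg K$ on the support of $\kappa_2$. So lemma \ref{lmv} and Chebyshev's inequality show that, outside four more sets,
\begin{equation}\label{good}
M_tF_2\ll V^{-1/2},\qquad M_t|F_2|\ll A_0^{1/2},\qquad
\langle\kappa_3,\fG\rangle\ll1,\qquad \langle\kappa_2,\fG\rangle\ll K^{-C_1-1}.
\end{equation}
Let $\mathcal N$ be the set of $t\in J$ which satisfy \eqref{slow} and \eqref{good} and for which $\fF$ does not change sign in $[t-h,t+h]$. We show that $SW$ is small on most of $\mathcal N$.

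\emph{Step 1: $F$ is small.} Let $t\in\mathcal N$. Since $W\ge0$, we have $M_t|F|=|M_tF|$. By \eqref{st}, \eqref{slow}, Cauchy's estimate and one integration by parts, $M_tF_1\ll_Ve(t)/A_0$. On $|u|\le r_0$ the factor $e^{iu\ell(t)}$ makes $\gg A_0$ turns while $EW$ is nearly constant, so $M_t|F_1|\gg e(t)/V$. Hence
$$
\frac{e(t)}V\ll M_t|F|+M_t|F_2|\le|M_tF_1|+2M_t|F_2|\ll_V\frac{e(t)}{A_0}+A_0^{1/2}.
$$
If $A_0$ is large in terms of $V$, this gives $e(t)\ll_VA_0^{1/2}$, and then
$$
M_t|F|\le|M_tF_1|+|M_tF_2|\ll V^{-1/2}.
$$
Any compact subset of $\bigcup_{t\in\mathcal N}(t-h,t+h)$ is covered by finitely many of these intervals with multiplicity at most two. So the integral of $|F|$ over this union is $O(V^{-1/2}H)$. After discarding a seventh set, we have for $t\in\mathcal N$
\begin{equation}\label{loc}
\frac1{r_0}\int_{-r_0}^{r_0}|F(t+u)|\,du\ll V^{-1/2}.
\end{equation}
Since $W(t)\le2W(t+u)$ in this integral, it follows that
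\begin{equation}\label{tests}
\langle\kappa_3,\fF\rangle\ll V^{-1/2},\qquad \langle\kappa_1,\fF\rangle\ll KV^{-1/2}.
\end{equation}

\emph{Step 2: $e(t)$ is bounded.} By \eqref{st} and \eqref{slow} we have $|\langle\kappa_3,\hat gE\rangle|\gg e(t)$. An integration by parts gives $\langle\kappa_3,\overline{\hat gE}\rangle\ll e(t)/A_0$. Now \eqref{good} and \eqref{tests} show that $e(t)\ll1$.

\emph{Step 3: $SW$ is small.} All moments of $k_0(u)$ and of $k_0(u)e^{-2iu\ell(T)}$ vanish, because $\alpha(x/\ln Y-B_2)$ vanishes near $x=0$ and near $x=2\ell(T)$. By \eqref{slow}, the $n$th derivative of $\beta(u/r_0)(t/T)^{iu}E(t+u)$ is $O_n(|E(t)|\ln^nX)$. Taylor's formula and \eqref{st} therefore give
$$
\langle\kappa_1,2\Real(\hat gE)\rangle\ll K^{-C_1-1}e(t)\ll K^{-C_1-1}.
$$
Together with \eqref{good} and \eqref{tests}, this yields
\begin{equation}\label{small}
\langle\kappa_0,\fG\rangle\ll KV^{-1/2}+K^{-C_1-1}.
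\end{equation}

On the other hand, $k_0$ is entire and decays rapidly on horizontal lines. Moving the contour into the region of absolute convergence, we find
$$
\int k_0(u)(t/T)^{iu}L(\tfrac12+it+iu)\,du=S(t).
$$
The corresponding integrals for $\hat gE$ and its conjugate vanish when $K>B_1+1$, by the support of $\alpha$. So \eqref{st} and the convexity bound for $L$ give
$$
\int\kappa_0(u)\fG(t+u)\,du=\hat g(t)\bigl(S(t)+O(T^{-1/4})\bigr).
$$
As $W(t)\le X^C$, the estimate \eqref{small} becomes
$$
|S(t)|W(t)/\sqrt{\ln X}\ll KV^{-1/2}+K^{-C_1-1}.
$$
For large $K$ and then large $V$, the left side is less than $K^{-C_1}$.

Thus $\fF$ changes sign in $[t-h,t+h]$ whenever $t$ lies in the set of lemma \ref{lmol}\,b) and has not been discarded. This proves theorem \ref{th2} with $c_1=c_0/2$. \hfill$\square$

\begin{center}
{\bf \S 4. Proof of main lemma \ref{lmv}}
\end{center}

Let $\varphi_0(v)=\sum_nr(n)\vartheta(n)n^{-1/2}g(v+\ln n)$. Then
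\begin{equation}\label{head}
\varphi_0(v)\ll X^C(e^v/T)^{1/2},
\end{equation}
and $\fG$ is the Fourier transform of $\varphi_1(v)=\varphi(v)-\varphi_0(v)-\overline{\varphi_0(-v)}$. For real $\tau$ put
$$
\Phi_\tau(v)=\sum_\nu w_\nu\nu^{i\tau/\ln X}\varphi_1(v+\ln\nu).
$$
Its Fourier transform is the real function $\fG(t)W(t-\tau/\ln X)$, so $|\Phi_\tau|$ is even. We claim that for all $v_0$
\begin{equation}\label{flat}
\int|\Phi_\tau(v)|^2\beta(v-v_0)\,dv\ll(1+|\tau|)^C,
\end{equation}
with $\beta$ as in \S 3.

Let us first deduce the lemma. By \eqref{head} and the decay of $g$, the range $|v|>2\ln T$ contributes $O(1)$ to $\int|\Phi_0|^2$. So a) and b) follow from \eqref{flat} and Plancherel's theorem.

For c), put $m=\hat\kappa$. The left side of c) equals
$$
2\pi\int\Bigl|\sum_\nu w_\nu\,(m\varphi_1)(v+\ln\nu)\Bigr|^2dv .
$$
Cut the line into intervals $I$ of length $\ln X$. For $v\in I$ we may replace $m$ by $m\beta_I$, where $\beta_I$ is a smooth cutoff on the scale $\ln X$ equal to $1$ within distance $B\ln X$ of $I$. Write $(m\beta_I)(v)=\int\mu_I(\tau)e^{i\tau v/\ln X}d\tau$. The sum over $\nu$ becomes $\int\mu_I(\tau)e^{i\tau v/\ln X}\Phi_\tau(v)\,d\tau$. By \eqref{flat} and Cauchy's inequality, $I$ contributes
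$$
\ll\ln X\int|\mu_I(\tau)|^2(1+|\tau|)^Cd\tau\ll\sum_{i\le C}(\ln X)^{2i}\int|(m\beta_I)^{(i)}(v)|^2dv .
$$
Summation over $I$ and Plancherel's theorem give c).

It remains to prove \eqref{flat} for $v_0\ge0$. By \eqref{head} we may omit the term $\overline{\varphi_0(-v)}$ from $\varphi_1$. Put
$$
\Theta(\xi)=\int|g(v+\ln\xi)|^2\beta(v-v_0)\,dv .
$$
Then $\int|(\xi\partial_\xi)^i\Theta|\,d\xi/\xi\ll_i1$ for $i\ge0$.

\emph{The range $v_0\ge\frac14\ln T$.} Insert the series for $\varphi-\varphi_0$ and open the square. A term with $\nu m\ne\nu'n$ has the phase $2\pi(\nu'n-\nu m)e^v\cos\delta/\sqrt D$, whose derivative is $\gg X^{-C}T^{1/4}$ in modulus. The $i$th derivative of $|g|$ is $O_i(k^{i+1})$, and the terms with $\max(m,n)>T^2$ are negligible. Repeated integration by parts shows that the non-diagonal terms contribute $O(1)$.

To the diagonal we apply lemma \ref{lrs}\,a) with
$$
\Omega(\xi)=(1-\vartheta(\xi/\nu))(1-\vartheta(\xi/\nu'))\Theta(\xi),\qquad [\Omega]\ll X^{(B-B_1)/4}.
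$$
The errors sum to $O(1)$ if $B_1$ is large. The main terms sum to
$$
\int_0^\infty\Theta(\xi)\;\bbE\,\rho_X(\omega)\Bigl|\sum_\nu w_\nu\nu^{i\tau/\ln X}(1-\vartheta(\xi/\nu))\,\omega(\nu)\Bigr|^2\frac{d\xi}\xi .
$$
For $|\ln\nu|\le B\ln X$ we can write $1-\vartheta(\xi/\nu)=\int\mu_\xi(\tau')\nu^{i\tau'/\ln X}d\tau'$, where $\mu_\xi$ decays rapidly, uniformly in $\xi$. By lemma \ref{lmol}\,a) and Minkowski's inequality, the mean value under the integral is $O((1+|\tau|)^C)$. This proves \eqref{flat} in the present range.

\emph{The range $0\le v_0\le\frac14\ln T$.} By \eqref{head} we may now replace $\varphi_1$ by $\varphi$. For the diagonal we take $\Omega=\Theta$, for which $[\Theta]\ll T^{-1/8}$. It contributes $O((1+|\tau|)^C)$ as before.

For the non-diagonal terms fix $\nu,\nu'$, and write $\nu/\nu'=a/b$ with $a,b\le X^{2B}$. By \eqref{ray},
$$
\varphi(v+\ln\nu)\overline{\varphi(v+\ln\nu')}=\Psi(z(v)),
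$$
where
$$
\Psi(z)=\frac{(4\pi y\sqrt{ab})^k}{\Gamma(k)}f(az)\overline{f(bz)},\qquad
z(v)=x(v)+iy(v)=\frac{\nu e^v(-\cos\delta+i\sin\delta)}{a\sqrt D}.
$$
The function $\Psi$ is invariant under $\Gamma=\Gamma_1(abD)$. The trivial sup-norm bound $y^k|f|^2\le Q^C\langle f,f\rangle$ and the estimate $R_j\le Q^C$ give $\Psi\ll Q^C$. By Cauchy's estimates the same bound holds for $y\partial_y\Psi$ and $(y\partial_y)^2\Psi$.

Write $\Psi=\sum_l\Psi_l(y)e^{2\pi ilx}$. The term $l=0$ is the diagonal, so we must estimate
$$
I_l=\int\Psi_l(y(v))e^{2\pi ilx(v)}\beta(v-v_0)\,dv,\qquad l\ne0 .
$$
Here $|x'(v)|\ge X^{-C}$ and $y(v)\asymp y_0$, with $y_0\le X^CT^{-3/4}$. Two integrations by parts give $I_l\ll X^Cl^{-2}$.

For small $l$ we note that $I_l$ is the inner product of $\Psi$ with a Poincar\'e series
$$
P(z)=\sum_{\sigma\in\Gamma_\infty\backslash\Gamma}\psi(\Image\sigma z)e^{2\pi il\Real\sigma z},
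$$
where $\psi\ll y_0$ is supported in $y\asymp y_0$. Unfold $\langle P,P\rangle$. The identity contributes $O(y_0)$. The double cosets with lower left entry $\pm q$ contribute a Kloosterman sum times an integral over the region $y\asymp y_0$, $q|z|\asymp1$. This integral is $O(y_0/q)$, and it vanishes unless $q\ll1/y_0$.

In the Kloosterman sum, $abD$ divides $q$ and the variable is restricted to the classes $\pm1$ modulo $abD$. Detecting this condition by additive characters and applying Weil's bound, we see that the sum is $O(|l|^{1/2}q^{3/5})$. Therefore
$$
\langle P,P\rangle\ll|l|^{1/2}y_0^{2/5},\qquad I_l\ll X^C|l|^{1/4}T^{-3/20}.
$$
We use this for $|l|\le T^{1/20}$ and the previous bound for larger $|l|$. The result is $\sum_{l\ne0}|I_l|\ll X^CT^{-1/20}$. The sum over $\nu,\nu'$ is $O(1)$ if $A_0$ is large. This completes the proof of \eqref{flat}. \hfill$\square$

\begin{center}
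{\bf \S 5. Proof of main lemma \ref{lmol}: construction of the mollifier}
\end{center}

Let $\cP$ be empty in case I, and the set of prime divisors of $D$ in case II. Put
$$
\Pi_j=|P_j|^2\prod_{p\in\cP}l_{j,p}+\varepsilon_D\,\bbE|P_j|^2,\qquad
\trho_Z=\sum_jR_j\Pi_j\prod_{p\le Z,\ p\notin\cP}l_{j,p}\ \ge\rho_Z .
$$
In case I we take $\varepsilon_D=0$, so that $\trho_Z=\rho_Z$. In case II we take $\varepsilon_D>0$, depending only on $D$, so small that
\begin{equation}\label{reg}
\rho_Z\ge\tfrac12\trho_Z\quad\text{with probability at least }0.99 .
\end{equation}
To see that this is possible, fix the variables outside $\cP$. Then $\rho_Z\gg_DG$, where $G\ge0$ is a polynomial of length at most $D$ in the remaining variables, and $\trho_Z-\rho_Z$ is $\varepsilon_D$ times the mean of $G$. The non-negative polynomials of this length with mean $1$ form a compact set, and each vanishes only on a null set. So the probability that $G$ is less than $\varepsilon$ times its mean tends to $0$ with $\varepsilon$, uniformly in $G$.

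For $p\notin\cP$ we have
$$
|\partial_p\ln\trho_Z|\le\max_j|\partial_p\ln l_{j,p}|\le\frac4{\sqrt p-1}\le\frac{14}{\sqrt p}.
$$
This bound does not involve the number of newforms or their coefficients, and it is the source of the uniformity. Let $|a|\le\frac12$ and let $\varepsilon>0$ be an absolute constant. Lemma \ref{lap} provides a real polynomial $N$ in the $\omega(p)$, $p\le Z$, with
\begin{equation}\label{appr}
\|N\trho_Z^{\,-a}-1\|_8\le\varepsilon ,
\end{equation}
whose length and sum of absolute values of coefficients are at most $Z^{C(\varepsilon)}$. The bound for the coefficients follows from $\bbE\trho_Z^{\,\pm1}\le Z^C$. For the exponent $-1$, this is seen by keeping one $j$ with $\bbE|P_j|^2\ge Q^{-C}$.

In case II we first replace $\trho_Z^{\,a}$ by a Fej\'er mean in the variables of $\cP$. Since $\partial_p\ln\trho_Z\ll_D1$ for $p\in\cP$, a mean of order $O_D(1)$ has uniformly small relative error. It obeys the same derivative bounds in the other variables, and we apply $\cK$ in those. The extra length is at most $Z$ when $X_0$ is large.

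\begin{lemma}\label{lcmp}
For $Z\ge X$, $0\le\Real w\le1$ and $Y=X^K$,
$$
\Bigl\|\frac{\trho_Z(\omega_{Z,w})}{\trho_Z(\omega)}\Bigr\|_4\ll(1+|w|)^C,\qquad
\Bigl\|\frac{\trho_X}{\trho_Y}\Bigr\|_4\ll K^C .
$$
\end{lemma}

\begin{proof}
Let $\pi_j(\omega)$ be the $j$th term of $\trho_Z$ divided by $\trho_Z$. Then $\sum\pi_j=1$, and $\partial_p\ln\pi_j\ll p^{-1/2}$ for $p\notin\cP$. In case I the factor $\Pi_j$ is constant. In case II
$$
\Pi_j(\omega_{Z,w})/\Pi_j(\omega)\le1+O_D(|w|/\ln Z)\le1+|w| .
$$
By convexity, the fourth power of the first ratio in the lemma is at most
$$
(1+|w|)^4\sum_j\pi_j\prod_{p\le Z,\ p\notin\cP}e^{s_{j,p}},\qquad
s_{j,p}=4\ln\frac{l_{j,p}(\omega_{Z,w})}{l_{j,p}(\omega)} .
$$
The function $s_{j,p}$ depends only on $\omega(p)$, has mean zero, and is $O(\epsilon_pp^{-1/2})$, where $\epsilon_p=\min(1,|w|\ln p/\ln Z)$. As a function of $\omega(p)$, the weight $\pi_j$ is its mean times $1+O(p^{-1/2})$. So, integrating over $\omega(p)$ alone,
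$$
\int\pi_je^{s_{j,p}}\le(1+C\epsilon_p/p)\int\pi_j .
$$
We remove the factors $e^{s_{j,p}}$ one at a time and then sum over $j$. Since $\sum_{p\le Z}\epsilon_p/p\ll\ln(2+|w|)$, the first estimate follows.

For the second, take $Z=Y$ and $s_{j,p}=-4\ln l_{j,p}$ for $X<p\le Y$. This function is $O(p^{-1/2})$ and has mean $O(1/p)$, so the same argument applies with $\epsilon_p=1$.
\end{proof}

\emph{Step 1: the conditional variance of $S$.} Let $W_1$ be given by \eqref{appr} with $Z=Y$, $a=-\frac12$, $\varepsilon=\frac14$. Until $B_2$ is fixed, constants do not depend on it. They never depend on $K$. Write $v_n=\ln n/\ln Y$, let $b\in[B_2,B_2+1]$, and put
$$
S_b(\omega)=\sum_n\frac{r(n)\omega(n)}{\sqrt n}\,\alpha(v_n-b).
$$
Call an integer \emph{rough} if it has no prime factor $p\le Y$, and \emph{smooth} if it has no prime factor $p>Y$. Let $r_j^*(n)$ be the coefficients of $P_jL_j$. Then
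$$
S_b=\sum_{m\text{ rough}}\frac{c_m\omega(m)}{\sqrt m},\qquad c_m=\sum_jr_j(m)\xi_j(v_m),
$$
$$
\xi_j(v)=\sum_{n\text{ smooth}}\frac{r_j^*(n)\omega(n)}{\sqrt n}\,\alpha(v+v_n-b).
$$
Put $V_j=\prod_{p\le Y}m_{j,p}^{-1}$. For $s=0,1$ put $\alpha_s(v)=e^{-sv}\alpha(v)$. Plancherel's theorem gives
$$
\Sigma_s:=\sum_jR_jV_j\int e^{2s(b-v)}|\xi_j(v)|^2dv
=\frac1{2\pi}\int|\hat\alpha_s(\tau)|^2\rho_Y(\omega_{Y,s+i\tau})\,d\tau .
$$
We have
\begin{equation}\label{sig}
\|\Sigma_0W_1^2\|_2\ll1,\qquad \|\Sigma_1W_1^2\|_2\ll1,\qquad \bbE\,\Sigma_0W_1^2\gg1 .
\end{equation}
The upper bounds follow from lemma \ref{lcmp}, \eqref{appr} and H\"older's inequality. For the lower bound let $|\tau|\le1$, so that $|\hat\alpha(\tau)|\gg1$. The map $\omega\mapsto\omega'=\omega_{Y,i\tau}$ preserves the measure. By \eqref{reg}, lemma \ref{lcmp} with $w=-i\tau$, and \eqref{appr}, each of the inequalities
$$
\rho_Y(\omega')\gg\trho_Y(\omega'),\qquad \trho_Y(\omega')\gg\trho_Y(\omega),\qquad \trho_Y(\omega)W_1(\omega)^2\gg1
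$$
holds with probability at least $0.9$. This proves \eqref{sig}.

Let $\beta_1$ be smooth with bounded derivatives, $0\le\beta_1\le1$, equal to $1$ on $[B_2/2,B_2+2]$ and supported in $[B_2/2-1,B_2+3]$. Put
$$
\Sigma=\frac1{\ln Y}\sum_{m\text{ rough}}\beta_1(v_m)\frac{|c_m|^2}m .
$$
We have $(1-g_j(p))^{-1}=m_{j,p}\le(1-1/p)^{-4}$. So the fundamental lemma of the sieve \cite[Lemma 6.3]{IK} gives upper and lower bound sieve weights $\lambda_d^\pm$ for the rough numbers, supported on square-free smooth $d\le Y^C$ and bounded by $1$, such that
$$
\tfrac12V_j\le\sum_d\lambda_d^\pm g_j(d)\le\tfrac32V_j .
$$
The same weights serve for all $j$. Apply them to the non-negative sequence $\beta_1(v_m)|c_m|^2/m$, defined for all $m$, and use lemma \ref{lrs}\,b). Since $\xi_j(v)=0$ for $v>B_2+2$, and $e^{2(b-v)}\ge e^{B_2}$ for $v\le B_2/2$, we obtain
\begin{equation}\label{sieve}
\tfrac12(\Sigma_0-e^{-B_2}\Sigma_1)-\mathcal R\le\Sigma\le\tfrac32\Sigma_0+\mathcal R,
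\end{equation}
where
$$
\mathcal R\ll Y^{C-B_2/8}\sum_j\sum_{i\le C}\int_0^{B_2+3}|\xi_j^{(i)}(v)|^2dv .
$$
By Fourier inversion, $\|\xi_j^{(i)}(v)\|_4$ is at most a constant times the $L^4$ norm of $\sum_{n\text{ smooth}}r_j^*(n)\omega(n)n^{-1/2}$, which is at most $Y^C$. Also $|W_1|\le Y^C$. Hence $\|\mathcal RW_1^2\|_2\ll B_2Y^{C-B_2/8}$.

Now fix $B_2$ as a large absolute constant. Then \eqref{sig} and \eqref{sieve} give
\begin{equation}\label{var}
\bbE\,\Sigma W_1^2\gg1,\qquad \bbE\,\Sigma^2W_1^4\ll1 .
\end{equation}

\emph{Step 2: a Paley--Zygmund argument.} Consider the polynomials
$$
G_1=\frac{S_bW_1}{\sqrt{\ln Y}},\qquad
G_2=\frac{W_1}{\sqrt{\ln Y}}\sum_{m\text{ rough}}\beta_1(v_m)\frac{c_m\omega(m)}{\sqrt m}.
$$
Integrate first over the $\omega(p)$ with $p>Y$. A product of two of the numbers $m$ that occur has at most $4^{B_2+2}$ divisors. So \eqref{var} gives
$$
\bbE\,G_1\overline{G_2}=\bbE\,\Sigma W_1^2\gg1,\qquad \bbE|G_2|^4\le4^{B_2+2}\,\bbE\,\Sigma^2W_1^4\ll1 .
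$$
Lemma \ref{lrs}\,a), Plancherel's theorem and the invariance of the measure give
$$
\bbE|G_1|^2=\bbE\,\Sigma_0W_1^2+O(Y^{C-B_2/4})\ll1 .
$$

If a polynomial $G$ has length at most $T^{1/20}$, termwise integration shows that the average of $G(t)$ over an interval $J'$ of length at least $\sqrt T$ is $\bbE G+O(T^{-1/4}\bbE|G|)$. So for $A_0\ge CK$ the last three estimates hold also for averages over $J'$. Let $\mu$ be the proportion of $J'$ on which $|G_1|>c_2$. H\"older's inequality gives
$$
1\ll\Bigl|\frac1{|J'|}\int_{J'}G_1\overline{G_2}\,dt\Bigr|\ll c_2+\mu^{1/4}.
$$
Therefore $\mu\ge3c_0$ for suitable absolute constants $c_2,c_0>0$.

\emph{Step 3: passage from $Y$ to $X$.} Apply \eqref{appr} with $Z=X$ and a small absolute $\varepsilon$. Let $N$ and $U$ be the polynomials obtained for $a=-\frac14$ and $a=\frac12$, and put
$$
W=N^2 .
$$
Then $\|W^2\trho_X\|_2\ll1$. The mean value in assertion a) equals $\bbE\,\rho_X(\omega_{X,-i\tau})W(\omega)^2$, so a) follows from lemma \ref{lcmp}.

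By H\"older's inequality and lemma \ref{lcmp},
$$
\|WU-1\|_2\ll\varepsilon,\qquad \|W_1U\|_2\ll K^C .
$$
These estimates also transfer to $J'$. If $\varepsilon$ is small in terms of $c_0$, then $WU\ge\frac12$ and $W_1U\ll K^C$ outside a proportion $2c_0$ of $J'$. At such points $|W_1|\le2W|W_1U|\ll K^CW$. So, by step 2,
$$
|S_b(t)|W(t)\gg K^{-C}\sqrt{\ln X}
$$
on a proportion at least $c_0$ of $J'$.

Finally, cut $J$ into intervals $J'$ of length between $\sqrt T$ and $2\sqrt T$. On each of them take $b=B_2+\ln(t'/T)/\ln Y$, where $t'$ is the left endpoint. Then $S(t)=S_b(t)+O(Y^CT^{-1/2})$ on $J'$, and b) follows. \hfill$\square$

\begin{center}
{\bf \S 6. Proof of lemma \ref{lap}: approximation by short polynomials}
\end{center}

We cut the primes into blocks and limit the degree in each block, as in the Brun--Hooley sieve and in \cite{RS}. The operator which limits the degree comes from the proof by Eskenazis and Ivanisvili \cite{EI} of the heat smoothing theorem of Mendel and Naor \cite{MN}. We adapt it from the discrete cube to the torus.

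Let $n$ be the largest integer with $Z^{2^{1-n}}\ge2$. For $1\le i\le n$, the $i$th block consists of the given primes with $Z^{2^{-i}}<p\le Z^{2^{1-i}}$. Put
$$
n_i=\min(i,n+1-i),\qquad \lambda_i=64n_i^2 .
$$
Then $\sum1/\lambda_i\le1/16$. In the $i$th block we have $\sum1/p\ll1$. We also have $p\ge2^{2^{n_i-2}}$ there, so $\lambda_i\ll\sqrt p$.

Fix a block. The \emph{degree} of $\prod\omega(p)^{e_p}$ is the sum of the $|e_p|$ over that block. Let $U_\zeta$ multiply each monomial by $\zeta^{\deg}$. For $-1\le\zeta\le1$ this is convolution with a probability measure, namely a product of Poisson kernels.

\emph{Step 1: limiting the degree.} We claim that for $0<s\le1$ and an integer $d\ge1$ there is a Fourier multiplier $R$ in the variables of the block which agrees with $U_{e^{-s}}$ in degrees $\ge d$ and satisfies
\begin{equation}\label{tail}
\|R\|_{L^q\to L^q}\le\exp(-d(s/4)^8),\qquad 2\le q\le16 .
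\end{equation}

The operator $U_\zeta$ is a contraction of $L^2$ for $|\zeta|\le1$, and of $L^\infty$ for $-1\le\zeta\le1$. Put $w=(1+\zeta)/(1-\zeta)$. In the upper or lower half of the unit disc, the harmonic measure of the semicircle at $\zeta$ is $\frac2\pi|\arg w|$. By the interpolation theorems of Stein and Riesz--Thorin, $U_\zeta$ is therefore a contraction of $L^q$, $2\le q\le16$, throughout the lens $|\arg w|\le\pi/16$.

The function $\psi(\zeta)=(w^8-1)/(w^8+1)$ maps this lens conformally onto the unit disc, with $\psi(0)=0$ and $0<\psi(e^{-s})\le1-(s/4)^8$. Let $\mu$ be the harmonic measure on the boundary of the lens at $e^{-s}$, and put
$$
R=\psi(e^{-s})^d\int\psi(\zeta)^{-d}U_\zeta\,d\mu(\zeta).
$$
This operator satisfies \eqref{tail}, and it preserves real functions because the lens is symmetric. For $e\ge d$ the function $\zeta^e\psi(\zeta)^{-d}$ is holomorphic in the lens, so $R$ acts as $U_{e^{-s}}$ in degree $e$. This proves the claim.

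\emph{Step 2: estimates for $u$.} Let $\ln u_i$ be the mean of $\ln u$ over the $i$th block. Changing $\omega(p)$ changes $\ln u$ by $O(p^{-1/2})$, so the Azuma--Hoeffding inequality gives
\begin{equation}\label{azuma}
\|(u/u_i)^{\pm1}\|_{2\lambda_i}\le e^{C\lambda_i}.
\end{equation}

Let $\omega'$ be obtained from $\omega$ by a random step with the kernel of $U_{e^{-s}}$. Then
\begin{equation}\label{noise}
\bbE\bigl(u(\omega')/u(\omega)\bigr)^\lambda\le e^{C\lambda^2s},\qquad|\lambda|\le\lambda_i .
\end{equation}
Indeed, the left side is $\bbE\,G_1G_2$, with $G_1=u^{-\lambda}$ and $G_2=U_{e^{-s}}u^\lambda$. Both functions satisfy $|\partial_p\ln G|\le100|\lambda|/\sqrt p\ll1$, so each varies by a bounded factor when only $\omega(p)$ varies. Moreover
$$
\frac d{ds}\,\bbE\,G_1G_2=-\sum_p\bbE\,G_1|\partial_p|G_2,
$$
where $|\partial_p|$ multiplies $\omega(p)^e$ by $|e|$. Integrate over $\omega(p)$ alone. Parseval's identity and $|e|\le e^2$ give
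$$
\Bigl|\int G_1|\partial_p|G_2\Bigr|\le\Bigl(\int|\partial_pG_1|^2\int|\partial_pG_2|^2\Bigr)^{1/2}\ll\frac{\lambda^2}p\int G_1G_2 .
$$
Summing over the block and integrating in $s$ proves \eqref{noise}.

Since $(e^x-1)^{16}\ll\cosh16x-1$, the estimate \eqref{noise} with $\lambda=\pm16$ gives
\begin{equation}\label{near}
\|(U_{e^{-s}}u)/u-1\|_{16}\ll s^{1/16}.
\end{equation}

\emph{Step 3: combining the blocks.} Define $q_0=16$ and $1/q_i=1/q_{i-1}+1/\lambda_i$, so that $8\le q_i\le16$. For any continuous $G$, H\"older's inequality and \eqref{noise} give
$$
\|(U_{e^{-s}}G)/u\|_{q_i}\le e^{C\lambda_is}\,\|G/u\|_{q_{i-1}} .
$$
The operator $R$ commutes with multiplication by $u_i$. So \eqref{tail}, \eqref{azuma} and two applications of H\"older's inequality give
$$
\|(RG)/u\|_{q_i}=\Bigl\|\frac{u_i}u\,R\Bigl(\frac Gu\cdot\frac u{u_i}\Bigr)\Bigr\|_{q_i}
\le\exp\bigl(C\lambda_i-d(s/4)^8\bigr)\|G/u\|_{q_{i-1}} .
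$$

Let $\varepsilon_i=\varepsilon'n_i^{-2}$, with $\varepsilon'$ small. In the $i$th block take $s=\varepsilon_i^{16}$, and let $d=d_i$ be the least integer for which the last exponential is at most $\varepsilon_i$. Then $d_i\ll_{\varepsilon'}i^C$. Put
$$
\cK_i=U_{e^{-s}}-R,\qquad \cK=\cK_n\cdots\cK_1 .
$$
By the last two inequalities and \eqref{near}, the numbers $\Delta_i=\|(\cK_i\cdots\cK_1u)/u-1\|_{q_i}$ satisfy
$$
\Delta_0=0,\qquad \Delta_i\le(1+C\varepsilon_i)\Delta_{i-1}+C\varepsilon_i .
$$
Hence $\Delta_n\ll\varepsilon'$, which is the required approximation if $\varepsilon'$ is small enough.

The multipliers $\cK_i$ commute, and $\cK_i$ annihilates all monomials of degree $\ge d_i$ in the $i$th block. So $\cK u$ has length at most $Z^{B(\varepsilon)}$, because $\sum_i2^{1-i}d_i\ll_\varepsilon1$. \hfill$\square$

\begin{center}
{\bf \S 7. Proofs of lemma \ref{lexp} and proposition \ref{pr}}
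\end{center}

\begin{proof}[Proof of lemma \ref{lexp}]
Translate $J$ so that its centre is $0$, and let $M(R)=\max_{|s|\le R}|G(s)|$. We begin with a growth estimate of the kind due to Tijdeman \cite{Tij}. Newton's interpolation formula for $\lambda\mapsto e^{i\lambda s}$ at the nodes $\lambda_1,\dots,\lambda_n$ gives
$$
G(s)=\sum_{0\le j<n}d_j(s)\Bigl[\prod_{l\le j}(-i\partial-\lambda_l)G\Bigr](0),\qquad
|d_j(s)|\le\frac{|s|^je^{\Delta|s|}}{j!}.
$$
By Cauchy's estimates, the expression in square brackets is at most $j!H^{-j}e^{\Delta H}M(H)$ in modulus. Since $n\le\Delta H$, we get $M(21H)\le e^{C\Delta H}M(H)$.

Choose $|s_0|\le H$ with $|G(s_0)|=M(H)$. By Jensen's formula, $G$ has $O(\Delta H)$ zeros $s_l$ with $|s_l-s_0|\le10H$. By Landau's lemma \cite[\S 3.9]{Ti},
$$
\frac{G'}G(s)=\sum_l\frac1{s-s_l}+O(\Delta),\qquad|s-s_0|\le5H .
$$
Thus $G(t+u)/G(t)=e^{O(\Delta|u|)}\prod_l(1+u/(t-s_l))$. In view of the inequality $|(1+w)e^{-w}-1|\le e^{|w|^2}-1$, it is enough to show that, outside a set of measure $\varepsilon H$,
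$$
\sum_l\frac1{t-s_l}\ll_\varepsilon\Delta,\qquad \sum_l\frac1{|t-s_l|^2}\ll_\varepsilon\Delta^2 .
$$
The first bound follows from Kolmogorov's weak type inequality for the Hilbert transform. Indeed, the imaginary part of the sum is a signed sum of $O(\Delta H)$ Poisson kernels, and the real part is the Hilbert transform of a measure of mass $O(\Delta H)$.

For the second bound, delete intervals of length $\varepsilon/(C\Delta)$ around the points $\Real s_l$. The integral of the sum over the remaining set is $O(\Delta^2H/\varepsilon)$, and Chebyshev's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of proposition \ref{pr}]
It is classical that $f\in S_k(\Gamma_0(D))$ in both cases, and neither space contains old forms. The function $\eta_0(y)=y^{1/4}\eta(iy)$ is positive and satisfies $\eta_0(1/y)=\eta_0(y)$. So, up to a positive constant,
$$
\Lambda(\tfrac12+it)=\int\phi(v)e^{itv}dv,\qquad \phi(v)=\bigl(\eta_0(\sqrt De^v)\,\eta_0(\sqrt De^{-v})\bigr)^k .
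$$
Since $\phi$ is even, \eqref{fe} holds with $\theta=1$.

Each function $\ln(1-\exp(-2\pi ne^v))$ is concave. The product formula for $\eta$ therefore gives $(\ln\phi)''\le-a$, where $a=\pi k\sqrt D/6$. Hence $\int\phi=-\int v\phi'\ge a\int v^2\phi$, and
$$
\int\phi(v)\cos tv\,dv\ge\Bigl(1-\frac{t^2}{2a}\Bigr)\int\phi(v)\,dv>0\qquad\text{for }t^2\le k\sqrt D .\qedhere
$$
\end{proof}

\end{document}
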